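# Releasing Cuts with Local Edge Differential Privacy: The Power of $r$ Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

Under local edge differential privacy (LEDP), each vertex of a graph sees only its own adjacency list and communicates through private randomizers. We determine the power of every fixed number of rounds for a basic task in this model: releasing a synthetic graph that approximates all cuts of the input up to a small fraction of its number of edges.

We prove that, for constant privacy parameter, $r$ rounds suffice when the average degree is above $n^{1/(r+1)}\,\mathrm{polylog}(n)$ and do not suffice when it is below a constant times $n^{1/(r+1)}$. Here $n$ is the number of vertices. Thus every additional round gives a polynomial improvement. The previously known guarantee was that of Randomized Response, which needs average degree $\sqrt n$.

The algorithm is purely private, works on all graphs, and also approximates the normalized adjacency matrix in spectral norm. It is not computationally efficient. The lower bound holds for arbitrary pure randomizers, even though each edge is known to two parties. It shows that one round can multiply the information about a hidden partition by little more than the degree.

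## 1 Introduction

Cuts describe how the parts of a network are connected, and they underlie clustering, partitioning and community detection. A *synthetic graph* with approximately the right cut values can be released once and then used for all of these tasks. Releasing such a graph with differential privacy [DMNS06] is a central problem of private graph analysis [GRU12, EKKL20].

In the *central model*, a trusted curator holds the graph. For a graph with $n$ vertices and $m$ edges, the curator can approximate all cuts with additive error $\tilde O(\sqrt{mn})$ [EKKL20]. This is a small fraction of $m$ as soon as the average degree is polylogarithmic.

In the *local model*, there is no curator, and each vertex randomizes its own messages to an untrusted server. The graph version of this model was introduced in order to generate synthetic graphs [QYY+17]. To our knowledge, the best published worst-case guarantee for cuts, with any number of rounds, is still that of Randomized Response [War65]. Its error is $O(n^{3/2})$ [GRU12], which is useful only above average degree $\sqrt n$.

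Eden, Liu, Raskhodnikova and Smith [ELRS23] began the systematic study of what interaction can and cannot do in this model. They showed that Randomized Response is optimal among noninteractive algorithms for counting triangles. They also gave the first lower bound specific to interactive LEDP algorithms, and asked whether interaction improves the worst-case error. Chen and Peng [CP26] recently showed that it does: two rounds achieve the interactive lower bound of [ELRS23]. For worst-case triangle counting at constant privacy, then, there are only two levels of accuracy.

We show that for cuts there are infinitely many levels, and we locate each of them.

### 1.1 Results

Table 1 compares our bounds with earlier ones. We write $c_G(S)$ for the total weight of the edges of $G$ that leave the vertex set $S$.

| Model | Bound | Previous results | Our results |
|---|---|---|---|
| Noninteractive | Lower | $\Omega(1)$ | $\Omega(n^{1/2})$, Theorem 1.1 |
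| Noninteractive | Upper | $O(n^{1/2})$ [GRU12] | |
| $r$ rounds | Lower | $\Omega(1)$ | $\Omega(n^{1/(r+1)})$, Theorem 1.1 |
| $r$ rounds | Upper | $O(n^{1/2})$ [GRU12] | $O(n^{1/(r+1)}\log^{5/2}n)$, Theorem 1.2 |

*Table 1: The average degree above which all cuts can be released with error $\eta m$, for constant $r$, $\varepsilon$ and small constant $\eta$. The previous lower bounds are those of the central model.*

#### 1.1.1 Lower Bound for $r$ Rounds

**Theorem 1.1 (Lower bound, informal version).** *Let $\varepsilon\le1$ and $10^4n\le m\le 2^{-O(r)}\,n^{1+1/(r+1)}$. Every $r$-round $\varepsilon$-LEDP algorithm that approximates all cuts of graphs with at most $m$ edges has additive error $\Omega(m)$. This remains true if a constant multiplicative error is allowed as well.*

In this range, no algorithm does much better than releasing the empty graph. The formal version is Theorem 3.1. It also shows that, when each vertex has a constant privacy budget, matching the central error $\tilde O(\sqrt{mn})$ takes $\Omega(\log n/\log\log n)$ rounds.

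#### 1.1.2 A Matching Algorithm

Let $A_G$ be the adjacency matrix of $G$, and put $\|x\|_\lambda^2=\sum_v(\deg_G(v)+\lambda)x_v^2$.

**Theorem 1.2 (Upper bound).** *Let $n$ be sufficiently large, $1\le r\le\log_2n$, and $\varepsilon,\eta\in(0,1]$. There is an $r$-round $\varepsilon$-LEDP algorithm that, on every $n$-vertex graph $G$, outputs a graph $H$ with nonnegative weights such that, with probability at least $1-1/n$,*
$$|x^\top(A_G-A_H)y|\le\eta\,\|x\|_\lambda\|y\|_\lambda\quad\text{for all }x,y\in\mathbb R^n,\qquad\text{where }\lambda=2^{O(r)}\,\frac{n^{1/(r+1)}\log^{5/2}n}{\eta^3\varepsilon}.$$
*In particular, $|c_G(S)-c_H(S)|\le\eta(2m+\lambda n)$ for all $S$.*

This type of guarantee is close to the additive sparsification of Bansal, Svensson and Trevisan [BST19]. It preserves the spectrum of the regularized normalized adjacency matrix. It also yields a $(1-O(\eta))$-approximate maximum cut whenever $m\ge\lambda n$.

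#### 1.1.3 A Strict Round Hierarchy

**Corollary 1.3.** *Fix $\varepsilon\in(0,1]$ and $a\in(0,1)$ such that $1/a$ is not an integer. For graphs with at most $m=n^{1+a}$ edges, $\lfloor1/a\rfloor$ rounds suffice to release all cuts with error $m^{1-\Omega(1)}$. With fewer rounds, the error is $\Omega(m)$.*

For the first claim, apply Theorem 1.2 with $r=\lfloor1/a\rfloor$ and $\eta=n^{-(a-1/(r+1))/4}$. The second claim is Theorem 1.1.

Several questions remain open. Our server solves a problem that we do not know how to solve in polynomial time. Our lower bound is for pure privacy, and our dependence on $\eta$ and $\varepsilon$ is not claimed to be optimal. We also do not know whether the same exponent is achievable when the relative error is measured against each cut instead of against degrees.

### 1.2 Technical Overview

**The lower bound.** Give each vertex a hidden random sign, and join vertices of equal sign with probability $d/n$. A good cut approximation reveals most of the signs, so the transcript must carry $\Omega(n)$ bits about them. We show that $t$ rounds reveal only about $d^{t+1}$ bits.

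The difficulty, as in [ELRS23], is that edges are shared, so the inputs of the vertices are dependent even given the signs. We therefore single out one vertex $v$. Every other vertex knows a single bit of the adjacency list of $v$ and uses it privately. Its behavior can thus be simulated from a noisy copy of that bit, as in the reductions to Randomized Response of [KOV15, VW21]. We choose the noise so that the simulation stays private for all *other* edges.

What remains is a two-party protocol between $v$ and the rest of the graph. We analyze it by adapting an argument of Hadar, Liu, Polyanskiy and Shayevitz [HLPS19] for correlation estimation. The information about the sign of $v$ is at most about $d/n$ times the information about the other signs *one round earlier*, plus $d^2/n$. The latter information is bounded by induction, with $v$ removed.

**The algorithm.** The server keeps an estimate of the normalized adjacency matrix. It also keeps about $\lambda$ samples from a Gaussian whose covariance $Q$ covers every direction in which the estimate is poor. It does not know $Q$. Initially $\operatorname{tr}Q\approx n/\lambda$.

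In each round, the vertices privately multiply the samples by the adjacency matrix. The server fits a new graph to the answers, and the residuals become the new samples. Sparse recovery shows that the trace drops by a factor of about $\lambda$. After $r$ rounds the trace is smaller than the number of samples, so the samples span all remaining error. Randomized Response then corrects the estimate on that small subspace.

The main obstacle is that the fitted graph may introduce new errors in directions that $Q$ does not cover. Spending a round to check it would lose a factor of two in the exponent. Instead, we require the fit to come with a public covariance that covers the change and is consistent with the samples. This certificate lets us sample the new errors within the same round.

### 1.3 Additional Related Work

Our algorithm is a relative of the noisy power method [HP14]. Fan, Liu, Peng, Xu and Zou [FLP+26] use powers of the adjacency matrix to improve spectral approximation in the central model. For other recent central algorithms for cuts, see [ACD+25, EKK+26, LM26]. In the local model, spectral clustering has been analyzed for Randomized Response [HSN22] and for power iteration on well-clustered graphs of minimum degree $\tilde\Omega(\sqrt n)$ [SM25].

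Chen and Peng [CP26] fit a public fractional graph to private sketches in order to count subgraphs, with error measured in Frobenius norm. Our fitting step is of the same kind, and it also draws on the Dantzig selector [CT07] and the projection mechanism [NTZ13]. Chen and Peng also replace Gaussian noise by purely private noise; we prove the version that we need in Lemma A.1.

For ordinary, non-graph data, round separations in the local model follow from pointer chasing [JMR20]. Those arguments rely on each record being held by one party.

### 1.4 Organization

Section 2 defines the model. Section 3 proves the lower bound, and Section 4 presents and analyzes the algorithm. Appendix A contains a privacy tool and a concentration bound.

## 2 Background on Differential Privacy

**Definition 2.1 ([DMNS06]).** A randomized algorithm $\mathcal M$ is *$\varepsilon$-differentially private* ($\varepsilon$-DP) if $\Pr[\mathcal M(x)\in O]\le e^\varepsilon\Pr[\mathcal M(x')\in O]$ for all events $O$ and all neighboring inputs $x,x'$.

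Graphs are neighbors if they differ in one edge, and adjacency vectors are neighbors if they differ in one bit. Privacy parameters add under adaptive composition and are preserved by postprocessing.

### 2.1 The Local Model

**Definition 2.2 (LEDP, following [ELRS23]).** In each round of an *$r$-round protocol*, the server assigns a randomized map to every vertex, based on public coins and the transcript so far. Each vertex applies its map to its adjacency vector, and all answers are added to the transcript. The output is computed from the transcript. The protocol is *$\varepsilon$-LEDP* if the transcript, together with the public coins, is $\varepsilon$-DP as a function of the graph.

We write probabilities as if messages were discrete; in general, they should be read as densities. Fix the public coins, and let $\Pi_t$ be the transcript of the first $t$ rounds. If $a_v$ is the adjacency vector of $v$, then
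$$\Pr[\Pi_t=\pi_t\mid G]=\prod_vf_v(\pi_t\mid a_v).$$
Here $f_v(\pi_t\mid a)$ is the probability that $v$, holding $a$, sends its messages in $\pi_t$ when the other messages are those in $\pi_t$.

For fixed $a$, the function $f=f_v(\cdot\mid a)$ is a *strategy*. This means that it is nonnegative, that $f(\pi_0)=1$, and that $f(\pi_t)$ depends only on $\pi_{t-1}$ and the $t$-th message of $v$ and sums over that message to $f(\pi_{t-1})$. Conversely, every strategy can be implemented by sending messages with probabilities $f(\pi_t)/f(\pi_{t-1})$.

**Definition 2.3.** A protocol has *vertex budget $b$* if $f_v(\pi_t\mid a)\le e^bf_v(\pi_t\mid a')$ for all $v$, all $t$, all $\pi_t$ and all neighboring $a,a'$.

**Lemma 2.4.** *A protocol with vertex budget $b$ is $2b$-LEDP. An $r$-round $\varepsilon$-LEDP protocol may be assumed to have vertex budget $2r\varepsilon$.*

*Proof.* An edge affects two factors of the product, which proves the first claim. For the second, note that the same histories are possible on all graphs. After an impossible history, let every vertex send a fixed message. After a possible history, the probability of the next message of $v$ is a ratio of two probabilities of transcript events. Changing an edge at $v$ changes each of them by a factor of at most $e^\varepsilon$. Multiply over the $r$ rounds. ∎

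## 3 The Lower Bound

We restate Theorem 1.1 formally.

**Theorem 3.1.** *There is a constant $c>0$ such that the following holds for all sufficiently large $n$. Let $r\ge1$, $b>0$, $\alpha\ge1$ and*
$$10^4\le d\le\frac{c\,n^{1/(r+1)}}{r^2e^{4b}}.$$
*Suppose an $r$-round protocol with vertex budget $b$, on every graph $G$ with at most $dn$ edges, outputs with probability at least $2/3$ a function $\hat c$ such that*
$$c_G(S)/\alpha-\beta\le\hat c(S)\le\alpha\,c_G(S)+\beta\qquad\text{for all }S.$$
*Then $\alpha\beta>dn/5000$.*

Theorem 1.1 follows by Lemma 2.4, with $b=2r$ and $m=dn$.

Throughout this section, $p=d/n$. A *planted instance* has a vertex set $V$ with $|V|\le n$ and independent labels $X_v\in\{\pm1\}$, which may be biased. Each pair with equal labels is an edge independently with probability $p$, and there are no other edges. Entropies are in nats. For a vector $X$ of $N$ signs, its *entropy deficit* given a random variable $Z$ is
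$$\operatorname{def}(X\mid Z)=N\ln2-H(X\mid Z).$$

Section 3.1 shows that an accurate protocol reveals much information about $X$. Section 3.2 analyzes a single vertex, and Section 3.3 bounds the information by induction.

### 3.1 Reduction from Label Recovery to Cut Approximation

**Lemma 3.2.** *Run a protocol with the accuracy guarantee of Theorem 3.1 on the planted instance with $n$ unbiased labels. If $\alpha\beta\le dn/5000$, then its transcript $\Pi$ satisfies $I(X;\Pi)\ge n/4$.*

*Proof.* With probability $1-o(1)$, the following three statements hold:

- The graph has at most $dn$ edges.
- Both label classes have size in $[0.49n,0.51n]$.
- Every set $S$ that separates at least $n^2/1000$ equal-label pairs has $c_G(S)\ge dn/2000$.

The last statement follows from a Chernoff bound, which gives failure probability $e^{-dn/8000}$ for each $S$, and a union bound over $2^n$ sets.

Suppose also that $\hat c$ is accurate. Let $\hat S$ minimize $\hat c$ among sets of size in $[0.49n,0.51n]$. A label class has cut value zero, so $\hat c(\hat S)\le\beta$ and $c_G(\hat S)\le2\alpha\beta<dn/2000$. Hence $\hat S$ separates fewer than $n^2/1000$ equal-label pairs.

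Let $t_1,t_2$ be the sizes of the smaller parts into which $\hat S$ splits the two classes. Then $0.245n(t_1+t_2)\le n^2/1000$, so $t_1+t_2\le0.005n$. The two larger parts lie on opposite sides, because $\hat S$ is nearly balanced. Thus $\hat S$ determines $X$ up to a global sign and $0.005n$ errors, which leaves at most $2e^{0.032n}$ possibilities.

All of this happens with probability at least $0.65$. By Fano's inequality, $I(X;\Pi)\ge0.65\,n\ln2-0.032n-2\ln2\ge n/4$. ∎

### 3.2 An Information Bound for One Vertex

In the next lemma, $a$ will be the adjacency vector of one vertex, $s$ its label, and $X$ the labels of the other vertices. The decomposition (1) follows [HLPS19]. The bound on each term is where privacy enters.

**Lemma 3.3.** *Fix $s\in\{\pm1\}$ and $N\le n$. Let $(X_u,a_u)_{u\in[N]}$ be independent pairs, where $X_u\in\{\pm1\}$ has any distribution, $a_u\sim\mathrm{Ber}(p)$ if $X_u=s$, and $a_u=0$ otherwise. Let $Z$ be the output of a channel, defined for all $(x,a)$, of the form*
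$$\Pr[Z=z\mid x,a]=F_z(a)\,\Gamma_z(x).$$
*Suppose $F_z(a)\le KF_z(a')$ for all neighboring $a,a'$, where $1\le K\le1/(2p)$. Call the resulting law $P$. Let $\bar P$ be the law obtained when the $a_u$ are instead i.i.d. $\mathrm{Ber}(p/2)$ and independent of $X$. Then*
$$\mathrm{KL}(P_{XZ}\,\|\,\bar P_{XZ})\le17K^2p\,\big(\operatorname{def}(X\mid Z,a)+d\big).$$

*Proof.* By symmetry, let $s=1$. Entropies and mutual informations refer to $P$. Under $\bar P$, the vectors $X$ and $a$ are independent given $Z$, because the channel factorizes. Both laws use the same channel, so the chain rule gives
$$\sum_u\mathrm{KL}(P_{X_ua_u}\|\bar P_{X_ua_u})=\mathrm{KL}(P_{XaZ}\|\bar P_{XaZ})\ge\mathrm{KL}(P_{XZ}\|\bar P_{XZ})+I(X;a\mid Z).$$
Let $U_u=(Z,X_{<u},a_{>u})$. Then $I(X;a\mid Z)=\sum_uI(X_u;a\mid Z,X_{<u})\ge\sum_uI(X_u;a_u\mid U_u)$. Therefore
$$\mathrm{KL}(P_{XZ}\|\bar P_{XZ})\le\sum_u\delta_u,\qquad\delta_u:=\mathrm{KL}(P_{X_ua_u}\|\bar P_{X_ua_u})-I(X_u;a_u\mid U_u).\tag{1}$$

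Fix $u$ and write $U=U_u$. Let $P'$ be the law in which only $a_u$ is replaced by an independent $\mathrm{Ber}(p/2)$ bit, and let $\mathbb E'$ be its expectation. Then
$$\frac{dP}{dP'}=1+X_u\,\phi(a_u),\qquad\text{where }\phi(1)=1\text{ and }\phi(0)=-\frac p{2-p}.$$

To compute the probability of $U$ given $(X_u,a_u)$, we average $F_z$ over $a_{<u}$ given $X_{<u}$, and separately average $\Gamma_z$ over $X_{>u}$ given $a_{>u}$. The result is a function of $a_u$, whose two values are within a factor $K$, times a function of $X_u$. So under $P'$, the variables $X_u$ and $a_u$ are independent given $U$, and $P'[a_u=1\mid U]\le Kp$. Put $\mu=\mathbb E'[X_u\mid U]$ and $\nu=\mathbb E'[\phi(a_u)\mid U]$. Then
$$|\nu|\le Kp,\qquad\mathbb E'[\phi(a_u)^2\mid U]\le2Kp.$$

The first term of $\delta_u$ equals $\mathrm{KL}(P_{UX_ua_u}\|P'_{UX_ua_u})$. By the chain rule and conditional independence under $P'$,
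$$\delta_u=\mathrm{KL}(P_{UX_u}\|P'_{UX_u})+\mathbb E_U\,\mathrm{KL}(P_{a_u|U}\|P'_{a_u|U})\le\mathrm{KL}(P_{UX_u}\|P'_{UX_u})+\mathrm{KL}(P_{Ua_u}\|P'_{Ua_u}).$$
The two likelihood ratios on the right are $1+X_u\nu$ and $1+\mu\phi(a_u)$. Bounding each divergence by the $\chi^2$-divergence gives
$$\delta_u\le K^2p^2+2Kp\,\mathbb E'[\mu^2].$$

It remains to return to $P$. We have $dP_U/dP'_U=1+\mu\nu\ge1/2$. Also, $\tilde\mu:=\mathbb E[X_u\mid U]=(\mu+\nu)/(1+\mu\nu)$ is within $2Kp$ of $\mu$. Hence $\mathbb E'[\mu^2]\le4\,\mathbb E[\tilde\mu^2]+16K^2p^2$. By Pinsker's inequality,
$$\mathbb E[\tilde\mu^2]\le2\big(\ln2-H(X_u\mid U)\big)\le2\big(\ln2-H(X_u\mid Z,a,X_{<u})\big).$$
Summing over $u$ and using $Kp\le1/2$, we get $\sum_u\delta_u\le16Kp\operatorname{def}(X\mid Z,a)+17nK^2p^2$. Since $np=d$, the lemma follows. ∎

### 3.3 Removing a Vertex and a Round

Set $\kappa=1/(8re^{b+1})$, $K=e^{b+1}/\kappa$ and $\Lambda=52K^2d$. We choose the constant $c$ in Theorem 3.1 so that $\Lambda\le n^{1/(r+1)}$. This also ensures $Kp\le1/2$.

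**Lemma 3.4.** *Let $0\le t\le r$. For every planted instance and every $t$-round protocol with vertex budget $b_t:=b+(r-t)/r$,*
$$\operatorname{def}(X\mid\Pi_t)\le\Lambda^t\big(\operatorname{def}(X)+d\big).$$

*Proof.* We use induction on $t$. The case $t=0$ is trivial. Let $t\ge1$. Public coins are independent of $X$, so we may fix them. Since the labels are independent,
$$I(X;\Pi_t)=\sum_vI(X_v;\Pi_t\mid X_{<v})\le\sum_vI(X_v;\Pi_t\mid X_{-v}).\tag{2}$$
Fix $v$, and let $a$ be its adjacency vector.

*Step 1: Simulating the other vertices.* Fix $u\ne v$ and all edges of $u$ other than $\{u,v\}$. Let $f^0$ and $f^1$ be the strategies of $u$ when $a_u=0$ and $a_u=1$. Define
$$g^i=f^i+\frac{\kappa}{1-2\kappa}\,(f^i-f^{1-i}),\qquad i\in\{0,1\}.$$
Since $|f^i-f^{1-i}|\le e^{b+1}f^i$, we have $|g^i-f^i|\le f^i/(4r)$. Thus $g^i$ is a nonnegative affine combination of strategies, and so it is a strategy. As a function of the other edges of $u$, it has budget at most
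$$b_t+\ln\frac{1+1/(4r)}{1-1/(4r)}\le b_t+\frac1r=b_{t-1}.$$

Moreover, $f^i=(1-\kappa)g^i+\kappa g^{1-i}$. Let $R$ be obtained from $a$ by flipping each bit independently with probability $\kappa$, and let each $u\ne v$ follow $g^{R_u}$. This does not change the joint law of the labels, the graph and the transcript. Now the other vertices depend on $a$ only through $R$.

*Step 2: Applying Lemma 3.3.* Let $M$ be the message of $v$ in round $t$, and let $Z=(R,\Pi_{t-1},M)$. Given $X_{-v}$, the graph $G-v$ is independent of $(X_v,a)$. Averaging over $G-v$ gives
$$\Pr[Z=z\mid X_{-v}=x,\,a,\,X_v]=F_z(a)\,\Gamma_z(x),\qquad F_z(a)=\Pr[R\mid a]\;f_v(\pi_{t-1},M\mid a),$$
where $\Gamma_z(x)$ is the expected product of the strategies of the other vertices. Changing a bit of $a$ changes $F_z$ by a factor of at most $e^{b+1}/\kappa=K$.

The same factorization holds, with the same $F_z$, when the other messages of round $t$ are included. Hence those messages are independent of $X_v$ given $(Z,X_{-v})$.

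Let $P^s$ be the law conditioned on $X_v=s$. The reference law $\bar P$ of Lemma 3.3 does not depend on $s$. Therefore
$$\begin{aligned}
I(X_v;\Pi_t\mid X_{-v})&\le I(X_v;Z\mid X_{-v})\le\mathbb E_{s\sim X_v}\,\mathrm{KL}\big(P^s_{X_{-v}Z}\,\|\,\bar P_{X_{-v}Z}\big)\\
&\le17K^2p\,\big(\operatorname{def}(X_{-v}\mid Z,a,X_v)+d\big).
\end{aligned}\tag{3}$$

*Step 3: Induction.* Let $W=(X_v,a,R)$. The message $M$ is generated from $a$ and $\Pi_{t-1}$, so the deficit in (3) equals $\operatorname{def}(X_{-v}\mid W,\Pi_{t-1})$.

Condition on a value of $W$. The labels $X_{-v}$ are still independent, so $G-v$ is a planted instance. The server can simulate $v$ with public coins. Thus $\Pi_{t-1}$ comes from a $(t-1)$-round protocol on $G-v$ with vertex budget $b_{t-1}$. By induction and averaging over $W$,
$$\operatorname{def}(X_{-v}\mid W,\Pi_{t-1})\le\Lambda^{t-1}\big(\operatorname{def}(X_{-v}\mid W)+d\big).$$

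Given $X_v$, the bit $a_u$ can be computed from a signal that reveals $X_u$ with probability $p$ and is blank otherwise. So $I(X_u;a_u\mid X_v)\le p$, and $\operatorname{def}(X_{-v}\mid W)\le\operatorname{def}(X)+d$. Substituting into (3) and (2),
$$I(X;\Pi_t)\le17K^2d\,\Big(\Lambda^{t-1}\big(\operatorname{def}(X)+2d\big)+d\Big)\le51K^2d\,\Lambda^{t-1}\big(\operatorname{def}(X)+d\big).$$
Adding $\operatorname{def}(X)$ completes the induction. ∎

*Proof of Theorem 3.1.* For unbiased labels, Lemma 3.4 gives $I(X;\Pi_r)\le\Lambda^rd=\Lambda^{r+1}/(52K^2)<n/4$. By Lemma 3.2, $\alpha\beta>dn/5000$. ∎

## 4 Releasing a Synthetic Graph in $r$ Rounds

In this section, we prove Theorem 1.2. We write $A=A_G$, and $\|\cdot\|$ denotes the Euclidean or operator norm. For a sufficiently large constant $C_0$, set
$$\theta=\frac{\eta}{2\cdot10^r},\qquad\varepsilon_0=\frac{\varepsilon}{6r},\qquad\varsigma=\frac{8\sqrt{r\ln n}}{\varepsilon_0},\qquad k=\Big\lceil\frac{C_0\,n^{1/(r+1)}\ln^2n}{\theta^2}\Big\rceil,$$
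$$\sigma=\varsigma\sqrt k,\qquad\lambda=\frac{\varsigma k}{\theta},\qquad\theta_t=10^{t-1}\theta,\qquad\rho_t=n^{1-t/(r+1)}.$$
This $\lambda$ has the size stated in Theorem 1.2, and $\sigma^2/\lambda^2=\theta^2/k$. A *batch* is an $n\times k$ matrix, whose columns we call samples. "With high probability" means with probability $1-O(n^{-2})$.

**Private sums.** A *sum query with scale $s$* specifies a set $U$ of vertices and public vectors $x_u$, $u\in U$, of dimension at most $rk$. The server first shortens any vector of norm above $2s\sqrt{rk}$ to that norm. Each vertex $v$ then releases $\sum_{u\in U}A_{vu}x_u+\zeta$, where $\zeta$ is the noise of Lemma A.1. This release is $\varepsilon_0$-DP, and $\zeta$ is within total variation distance $n^{-5}$ of $N(0,\sigma^2s^2I)$.

We analyze accuracy in the *ideal process*, in which the noise is exactly Gaussian and nothing is shortened. We check that, with high probability, no vector in this process needs shortening and each round has $O(\log n)$ sum queries. The two processes can then be coupled to agree except with probability $O(rn^{-2})$.

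### 4.1 The First Round and the Invariant

In round 1, each vertex releases its degree plus $\mathrm{Lap}(1/\varepsilon_0)$ noise. The server lets $D_v$ be $\lambda$ plus the positive part of this value. With high probability,
$$\max\{\lambda,\deg_G(v)\}\le D_v\le\tfrac32\big(\deg_G(v)+\lambda\big)\quad\text{for all }v,$$
and we assume this from now on. Let $D=\operatorname{diag}(D_v)$. For a matrix $B$, write $\bar B=D^{-1/2}BD^{-1/2}$. Let $\mathcal A$ be the set of symmetric nonnegative matrices with zero diagonal whose $v$-th row sum is at most $D_v$ for each $v$. Then $A\in\mathcal A$.

Each vertex also releases its adjacency vector by Randomized Response with parameter $\varepsilon_0$. From one report per pair, the server forms a symmetric unbiased estimate $\tilde A$ of $A$. The errors above the diagonal are independent and bounded by $O(1/\varepsilon_0)$. This estimate is used only in Section 4.3.

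**Definition 4.1.** The *invariant holds after round $t$* if the server has a matrix $B\in\mathcal A$ and $r-t+1$ unused batches, and there is a matrix $Q\succeq0$, not known to the server, such that:

- **(I1)** $\|(\bar A-\bar B)z\|\le\theta_t\|z\|+\|Q^{1/2}z\|$ for all $z$.
- **(I2)** $\operatorname{tr}Q\le\rho_t$.
- **(I3)** The unused samples are i.i.d. $N(0,Q)$, conditioned on the noisy degrees and counts and on the used batches, including the randomness that produced them. These data determine $B$ and $Q$.

To establish the invariant, the server draws $r$ batches of standard Gaussian vectors $g$. Still in round 1, it makes one sum query with scale $\lambda^{-1/2}$ on the rows of the concatenated batches divided by $\sqrt\lambda$. With high probability, no row needs shortening. Multiplying the answers by $D^{-1/2}$ gives $r$ batches with covariance
$$Q=\lambda^{-1}D^{-1/2}(A^2+\sigma^2I)D^{-1/2}.$$
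Take $B=0$. Then $\|\bar Az\|\le\lambda^{-1/2}\|AD^{-1/2}z\|\le\|Q^{1/2}z\|$. Also, $\operatorname{tr}Q\le n/\lambda+n\sigma^2/\lambda^2\le2n/k\le\rho_1$. So the invariant holds after round 1.

### 4.2 One Round of Refinement

Suppose the invariant holds after round $t<r$, and write $\rho=\rho_t$. Let $J=2\log_2n$ and $\tau=\theta^2\lambda/J$.

---

**Algorithm 1: Round $t+1$**

1. **Classes.** Let $Y$ be the first unused batch, and let $x_u\in\mathbb R^k$ be the $u$-th row of $D^{-1/2}Y$. Let $s_u$ be the least integer power of 2 with $s_u^2\ge\max\{\|x_u\|^2/k,\ \rho/(nD_u)\}$. Group the vertices into classes $V_j$ by their value of $s_u$, denoted $s_{(j)}$.

2. **Queries.** Make the following queries in the same round.
   - (a) Each $v$ releases $c_{vj}=\sum_{u\in V_j}A_{vu}$ plus $\mathrm{Lap}(1/\varepsilon_0)$ noise, for every $j$.
   - (b) For each $j$, make a sum query on $V_j$ with scale $s_{(j)}$. Its vectors are the rows of the concatenated unused batches, including $Y$, multiplied by $D^{-1/2}$. Let $z_{vj}\in\mathbb R^k$ be the part of the answer of $v$ that corresponds to $Y$.
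   - (c) Draw $r-t$ batches of standard Gaussian vectors $g$. Make a sum query with scale $\lambda^{-1/2}$ on their rows multiplied by $D^{-1/2}$.

3. **Mask.** Call $(v,j)$ *kept* if the noisy value of $c_{vj}$ is at least $2\tau$. For a matrix $M$, let $M^\circ$ retain the entries $M_{vu}$ with $u\in V_j$ and $(v,j)$ kept, and set all other entries to zero.

4. **Fit.** Find $B'\in\mathcal A$ and $\hat Q\succeq0$ that satisfy the following constraints. If there are none, output the empty graph.
   - **(F1)** Every row sum of $B'-B'^\circ$ is at most $3\theta^2\lambda$.
   - **(F2)** $\big|\big\langle z_{vj}-\sum_{u\in V_j}B'_{vu}x_u,\ x_w\big\rangle\big|\le4\sigma s_{(j)}^2\sqrt{k\ln n}$ for all $v$, all $j$ and all $w\in V_j$.
   - **(F3)** $(\bar B'-\bar B)^2\preceq2\theta_t^2I+2\hat Q$ and $\operatorname{tr}\hat Q\le\rho$.
   - **(F4)** $\|\hat Q^{1/2}D^{-1/2}\xi\|\le\frac4{\sqrt k}\big\|\sum_u\xi_ux_u\big\|+51\sqrt{\frac{\ln n}k}\sum_us_u|\xi_u|$ for all $\xi\in\mathbb R^n$.

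5. **New samples.** Let $P$ be the projection onto the eigenvectors of $\hat Q$ with eigenvalue at least $\theta_t^2$. Pair each unused sample $y$ outside $Y$ with one vector $g$.
   - Add up the kept answers to (b) for $y$ at each vertex, multiply by $D^{-1/2}$, and subtract $\bar B'^\circ y$. Call the result $h_1$.
   - Multiply the answers to (c) for $g$ by $D^{-1/2}$, and subtract $\bar B'g$. Call the result $h_2$.

   Replace $y$ by $\sqrt2\,\big(\theta_t^{-1}(I-P)h_1+Ph_2\big)$. Discard $Y$, and replace $B$ by $B'$.

---

**Lemma 4.2.** *With high probability, the following statements hold.*

1. *No vector needs shortening, there are at most $J$ classes, and $\sum_uD_us_u^2\le12\rho$.*
2. *Kept pairs have $c_{vj}\ge\tau$, and all other pairs have $c_{vj}\le3\tau$.*
3. *The pair $(A,Q)$ satisfies (F1)–(F4). In particular, the fit succeeds.*

*Proof.* By $\chi^2$ concentration, the $u$-th row of every unused batch has squared norm between $kQ_{uu}/2$ and $2kQ_{uu}$. Hence $Q_{uu}/D_u\le2s_u^2$, and the vectors in query (b) have norm at most $2s_u\sqrt{rk}$. The vectors in query (c) have norm at most $2\sqrt{rk/\lambda}$.

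Next, $\rho/n\le D_us_u^2\le4\max\{2Q_{uu},\rho/n\}$. This gives $\sum_uD_us_u^2\le12\rho$. Since $\lambda\le D_u\le(n+2)\lambda$, it also shows that any two scales are within a factor $4n$. So there are at most $J$ classes.

All Laplace errors are $O(\varepsilon_0^{-1}\log n)$, which is at most $\tau$. This gives item 2, and also (F1) for $A$.

For $B'=A$, the inner product in (F2) is a centered Gaussian with standard deviation at most $\sigma s_{(j)}^2\sqrt k$. So (F2) holds by a union bound. Constraint (F3) follows from (I1) and (I2). Constraint (F4) is Lemma A.2 for the covariance $D^{-1/2}QD^{-1/2}$, whose diagonal entries are at most $2s_u^2$. ∎

Assume these statements. Let $F=\bar A-\bar B'$ be the new error. Both $F$ and its masked version $F^\circ$ are small on the true covariance $Q$ and on the certificate $\hat Q$.

**Lemma 4.3.** *For $M\in\{F,F^\circ\}$ and $S\in\{Q,\hat Q\}$, we have $\|MS^{1/2}\|_F^2=O(\rho\log^2n/k)$. Moreover, $\|F-F^\circ\|\le4\theta$.*

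*Proof.* Let $\xi_{vj}$ be row $v$ of $A-B'$ restricted to $V_j$, and let $m_{vj}=\|\xi_{vj}\|_1$. Since $A,B'\in\mathcal A$,
$$m_{vj}\le2D_v,\qquad\sum_vm_{vj}\le2\sum_{u\in V_j}D_u.$$
Both $A$ and $B'$ satisfy (F2). Hence, for $\xi=\xi_{vj}$,
$$\Big\|\sum_u\xi_ux_u\Big\|^2=\sum_{w\in V_j}\xi_w\Big\langle\sum_u\xi_ux_u,\ x_w\Big\rangle\le8\,m_{vj}\,\sigma s_{(j)}^2\sqrt{k\ln n}.$$
Both $Q$ and $\hat Q$ satisfy (F4). Using $D_v\ge\lambda$ and $\sigma/(\lambda\sqrt k)=\theta/k$, we obtain
$$\frac{\|S^{1/2}D^{-1/2}\xi_{vj}\|^2}{D_v}=O\Big(\frac\sigma\lambda\sqrt{\frac{\ln n}k}+\frac{m_{vj}}{D_v}\cdot\frac{\ln n}k\Big)\,m_{vj}s_{(j)}^2=O\Big(\frac{\log n}k\Big)\,m_{vj}s_{(j)}^2.$$
The sum of $m_{vj}s_{(j)}^2$ over all $v$ and $j$ is at most $24\rho$. Row $v$ of $MS^{1/2}$ is a sum of at most $J$ of the vectors $D_v^{-1/2}S^{1/2}D^{-1/2}\xi_{vj}$. Cauchy–Schwarz gives the first claim.

For the second claim, let $N$ be $A-A^\circ$ or $B'-B'^\circ$. Its entries are nonnegative, its row sums are at most $3\theta^2\lambda$, and its $u$-th column sum is at most $D_u$. For unit vectors $y$ and $z$,
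$$|y^\top\bar Nz|^2\le\Big(\sum_{v,u}N_{vu}\frac{y_v^2}{D_v}\Big)\Big(\sum_{v,u}N_{vu}\frac{z_u^2}{D_u}\Big)\le3\theta^2.$$
Thus $\|F-F^\circ\|\le2\sqrt3\,\theta\le4\theta$. ∎

**Lemma 4.4.** *With high probability, the invariant holds after round $t+1$.*

*Proof.* **Property (I3).** The classes, the mask, $B'$ and $\hat Q$ depend only on earlier conditioned data, on $Y$, on the noise in the answers for $Y$, and on the noisy counts. In the ideal process, the other batches, the vectors $g$ and the noise in their answers are independent of all these. We have $h_1=F^\circ y+\zeta_1$ and $h_2=Fg+\zeta_2$, where $\zeta_1$ and $\zeta_2$ are independent Gaussians with diagonal covariances
$$(\Sigma_1)_{vv}=\frac{\sigma^2}{D_v}\sum_{j:\,(v,j)\text{ kept}}s_{(j)}^2,\qquad\Sigma_2=\frac{\sigma^2}{\lambda}D^{-1}\preceq\frac{\theta^2}kI.$$
So the new samples are i.i.d. $N(0,Q')$, where
$$Q'=2\theta_t^{-2}(I-P)\big(F^\circ QF^{\circ\top}+\Sigma_1\big)(I-P)+2P(F^2+\Sigma_2)P.$$

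**Property (I2).** Kept pairs have $c_{vj}\ge\tau$. Hence
$$\operatorname{tr}\Sigma_1\le\frac{\sigma^2}{\lambda\tau}\sum_{v,j}c_{vj}s_{(j)}^2=\frac Jk\sum_u\deg_G(u)\,s_u^2\le\frac{12J\rho}k.$$
Since $P\preceq\hat Q/\theta^2$, we have $\operatorname{tr}(PF^2P)\le\|F\hat Q^{1/2}\|_F^2/\theta^2$ and $\operatorname{tr}(P\Sigma_2P)\le\rho/k$. By Lemma 4.3,
$$\operatorname{tr}Q'=O\Big(\frac{\rho\log^2n}{\theta^2k}\Big).$$
For large enough $C_0$, this is at most $\rho\,n^{-1/(r+1)}=\rho_{t+1}$.

**Property (I1).** Let $E=\bar A-\bar B$ be the old error, so that $F=E-(\bar B'-\bar B)$. First let $z$ be a unit vector with $Pz=0$. By (F3), $\|(\bar B'-\bar B)z\|\le2\theta_t$. By Lemma 4.3, we can write
$$z':=F^{\circ\top}z=Ez-e,\qquad\|e\|\le6\theta_t.$$
Put $\ell=\|Ez\|$ and $w=\|Q^{1/2}z'\|$. Since $E$ is symmetric, applying the old (I1) to $z'$ gives
$$\ell^2=\langle z,Ez'\rangle+\langle Ez,e\rangle\le\theta_t(\ell+6\theta_t)+w+6\theta_t\ell.$$
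If $\ell\ge8\theta_t$, then $w\ge\ell^2-7\theta_t\ell-6\theta_t^2\ge\theta_t(\ell-8\theta_t)$. So in all cases $\ell\le8\theta_t+w/\theta_t$, and therefore $\|Fz\|\le10\theta_t+w/\theta_t$.

For an arbitrary $z$, apply this bound to $(I-P)z$ and add the contribution of $Pz$:
$$\|Fz\|\le10\theta_t\|z\|+\theta_t^{-1}\|Q^{1/2}F^{\circ\top}(I-P)z\|+\|FPz\|\le\theta_{t+1}\|z\|+\|Q'^{1/2}z\|.\qquad∎$$

### 4.3 The Output

After round $r$, one unused batch $Y$ remains. The server lets $P$ be the projection onto its column span and computes
$$T=\bar B+P\big(D^{-1/2}\tilde AD^{-1/2}-\bar B\big)P.$$
It outputs the graph $H$ whose adjacency matrix $A_H\in\mathcal A$ minimizes $\|\bar A_H-T\|$. No further communication is needed.

*Proof of Theorem 1.2.* **Privacy.** In each round, a vertex makes three releases, each of which is $\varepsilon_0$-DP. For queries (a) and (b), this holds because the classes are public and disjoint, so one bit affects only one class. None of this relies on the high-probability events above. The vertex budget is $3r\varepsilon_0=\varepsilon/2$, and the protocol is $\varepsilon$-LEDP by Lemma 2.4.

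**Accuracy.** By Section 4.1 and Lemma 4.4, the invariant holds after round $r$, with $\rho_r=n^{1/(r+1)}$. Let $E=\bar A-\bar B$. If $Pz=0$, then $Y^\top z=0$. Lemma A.2 and Cauchy–Schwarz give, with high probability and for all such $z$,
$$\|Q^{1/2}z\|\le36\sqrt{\frac{\ln n}k}\sum_u\sqrt{Q_{uu}}\,|z_u|\le36\sqrt{\frac{\rho_r\ln n}k}\,\|z\|\le\theta\|z\|.$$
By (I1), $\|E(I-P)\|\le2\theta_r$. Since $E$ is symmetric, $\|E-PEP\|\le4\theta_r$.

The matrix $\tilde A$ is independent of $P$ and $D$. Fix a unit vector $z$ in the range of $P$, and let $x=D^{-1/2}z$. Then $\|x\|^2\le1/\lambda$. By Hoeffding's inequality, $x^\top(\tilde A-A)x$ is subgaussian with parameter $O(1/(\varepsilon_0\lambda))$. The unit sphere of the range of $P$ has a $1/4$-net of size at most $9^k$. A union bound over this net gives, with high probability,
$$\|PD^{-1/2}(\tilde A-A)D^{-1/2}P\|=O\Big(\frac{\sqrt k}{\varepsilon_0\lambda}\Big)\le\theta.$$

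Hence $\|\bar A-T\|\le5\theta_r$. Because $A\in\mathcal A$, it follows that $\|\bar A-\bar A_H\|\le10\theta_r=\eta/2$. Finally, $D_v\le\frac32(\deg_G(v)+\lambda)$, so for all $x$ and $y$,
$$|x^\top(A-A_H)y|\le\frac\eta2\,\|D^{1/2}x\|\,\|D^{1/2}y\|\le\eta\,\|x\|_\lambda\|y\|_\lambda.$$
The bound for cuts follows by taking $x$ and $y$ to be the indicator vectors of $S$ and its complement. The total failure probability, including the coupling with the ideal process, is $O(rn^{-2})\le1/n$. ∎

## References

- **[ACD+25]** A. Aamand, J. Y. Chen, M. Dalirrooyfard, S. Mitrović, Y. Nevmyvaka, S. Silwal, Y. Xu. Breaking the $n^{1.5}$ additive error barrier for private and efficient graph sparsification via private expander decomposition. arXiv:2507.01873.
- **[AKM04]** S. Artstein-Avidan, B. Klartag, V. Milman. The Santaló point of a function, and a functional form of the Santaló inequality. *Mathematika*, 2004.
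- **[Bal86]** K. Ball. *Isometric problems in $\ell_p$ and sections of convex sets.* PhD thesis, Cambridge, 1986.
- **[BST19]** N. Bansal, O. Svensson, L. Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. FOCS 2019.
- **[CP26]** X. Chen, P. Peng. The power of interaction in locally edge-private subgraph counting. arXiv:2611.05038.
- **[CT07]** E. Candès, T. Tao. The Dantzig selector: statistical estimation when $p$ is much larger than $n$. *Annals of Statistics*, 2007.
- **[DMNS06]** C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.
- **[EKK+26]** M. Eliáš, G. Kamath, J. Kulkarni, G. Z. Li, J. Liu, S. Mahabadi, P. Peng, J. Tarnawski, H. Xu, Z. Zou. Polynomial-time differentially private synthetic graph release with nearly-linear additive error. arXiv:2611.06670.
- **[EKKL20]** M. Eliáš, M. Kapralov, J. Kulkarni, Y. T. Lee. Differentially private release of synthetic graphs. SODA 2020.
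- **[ELRS23]** T. Eden, Q. C. Liu, S. Raskhodnikova, A. Smith. Triangle counting with local edge differential privacy. ICALP 2023. arXiv:2305.02263.
- **[FLP+26]** C. Fan, J. Liu, P. Peng, H. Xu, Z. Zou. Private approximation of graph spectra and cuts via spectral amplifiers. arXiv:2607.18846.
- **[GRU12]** A. Gupta, A. Roth, J. Ullman. Iterative constructions and private data release. TCC 2012.
- **[HLPS19]** U. Hadar, J. Liu, Y. Polyanskiy, O. Shayevitz. Communication complexity of estimating correlations. STOC 2019.
- **[HP14]** M. Hardt, E. Price. The noisy power method: a meta algorithm with applications. NIPS 2014.
- **[HSN22]** J. Hehir, A. Slavković, X. Niu. Consistent spectral clustering of network block models under local differential privacy. *Journal of Privacy and Confidentiality*, 2022.
- **[JMR20]** M. Joseph, J. Mao, A. Roth. Exponential separations in local differential privacy. SODA 2020.
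- **[KOV15]** P. Kairouz, S. Oh, P. Viswanath. The composition theorem for differential privacy. ICML 2015.
- **[LM26]** C. Liu, B. Meng. Tight bounds for differentially private cut release. arXiv:2611.19538.
- **[NTZ13]** A. Nikolov, K. Talwar, L. Zhang. The geometry of differential privacy: the sparse and approximate cases. STOC 2013.
- **[QYY+17]** Z. Qin, T. Yu, Y. Yang, I. Khalil, X. Xiao, K. Ren. Generating synthetic decentralized social graphs with local differential privacy. CCS 2017.
- **[RWY10]** G. Raskutti, M. J. Wainwright, B. Yu. Restricted eigenvalue properties for correlated Gaussian designs. *JMLR*, 2010.
- **[SM25]** V. Suppakitpaisarn, S. Mukherjee. Locally differentially private graph clustering via the power iteration method. Preprint, 2025.
- **[VW21]** S. Vadhan, T. Wang. Concurrent composition of differential privacy. TCC 2021.
- **[War65]** S. L. Warner. Randomized response: a survey technique for eliminating evasive answer bias. *JASA*, 1965.

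## A Additional Tools

### A.1 Privacy Tools

We use the functional Santaló inequality [Bal86, AKM04]. Let $\varphi:\mathbb R^k\to\mathbb R\cup\{\infty\}$ be even and convex with $0<\int e^{-\varphi}<\infty$, and let $\varphi^*(z)=\sup_y(\langle y,z\rangle-\varphi(y))$. Then $\int e^{-\varphi}\int e^{-\varphi^*}\le(2\pi)^k$.

**Lemma A.1 (Nearly Gaussian noise with pure privacy).** *Let $n\ge2$, let $x_1,\dots,x_n\in\mathbb R^k$ have norm at most $\Delta$, and let $\sigma\ge\Delta\sqrt{14\ln n}/\varepsilon_0$. There is a probability density $\psi$ within total variation distance $n^{-5}$ of $N(0,\sigma^2I)$ such that $\psi(z\pm x_u)\le e^{\varepsilon_0}\psi(z)$ for all $z$ and $u$.*

*Proof.* Rescale so that $\sigma=1$, and let $\gamma$ denote the standard Gaussian measure and its density. Let
$$\mathcal K=\{y:|\langle y,x_u\rangle|\le\varepsilon_0\text{ for all }u\}.$$
Then $\gamma(\mathcal K)\ge1-2n\cdot n^{-7}\ge1-n^{-5}$.

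Let $\varphi(y)=\|y\|^2/2$ on $\mathcal K$ and $\varphi(y)=\infty$ elsewhere, and let $\psi$ be proportional to $e^{-\varphi^*}$. The supremum defining $\varphi^*$ ranges over $\mathcal K$. So $|\varphi^*(z\pm x_u)-\varphi^*(z)|\le\varepsilon_0$, which is the required ratio bound.

Also, $\varphi^*(z)\le\|z\|^2/2$, and the Santaló inequality gives $\int e^{-\varphi^*}\le(2\pi)^{k/2}/\gamma(\mathcal K)$. Hence $\psi(z)\ge\gamma(\mathcal K)\,\gamma(z)$ everywhere. The total variation distance is therefore at most $1-\gamma(\mathcal K)$. ∎

### A.2 Concentration Bounds

**Lemma A.2 ([RWY10, Theorem 1]).** *Let $Y\in\mathbb R^{n\times k}$ have i.i.d. $N(0,\Sigma)$ columns. With probability at least $1-c'e^{-ck}$, for absolute constants $c,c'>0$, every $\xi\in\mathbb R^n$ satisfies*
$$\|\Sigma^{1/2}\xi\|\le\frac4{\sqrt k}\|Y^\top\xi\|+36\sqrt{\frac{\ln n}k}\sum_u\sqrt{\Sigma_{uu}}\,|\xi_u|.$$

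The cited theorem has $\max_u\sqrt{\Sigma_{uu}}\,\|\xi\|_1$ in place of the last sum. The form above follows by discarding coordinates of variance zero and rescaling the others to variance one.
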